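\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[margin=2.2cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\CC}{C}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newcommand{\Gad}{G_{\mathrm{ad}}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{generalproblem}{Problem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Unitary representations of Chevalley groups over rings.\\ Levels and traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

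\begin{document}

\begin{abstract}
We prove that every unitary representation of a simply laced Chevalley group of rank at least $2$ over an arbitrary commutative ring generates a $C^*$-algebra with a trace. Over a Noetherian ring we obtain a \textit{standard description} of the closed ideals of the group $C^*$-algebra in terms of their \textit{levels}. Over an infinite integral domain, every faithful unitary representation of the adjoint group weakly contains the regular one. The results apply, in particular, to the universal lattices $\SL_n(\ZZ[x_1,\dots,x_k])$, $n\geq3$.
\end{abstract}
\maketitle

\section*{Introduction}

Our subject is the following problem.

\begin{generalproblem}
Let $R$ be a commutative ring with $1$, let $\Phi$ be an irreducible root system of rank at least $2$, and let $\Gamma$ be a discrete group with
$$\E(\Phi,R)\leq\Gamma\leq G(\Phi,R).$$
Describe the closed ideals of the full group $C^*$-algebra $C^*(\Gamma)$ in terms of the ideals of $R$. In particular, what do the maximal ideals look like, and does every nonzero quotient of $C^*(\Gamma)$ have a tracial state?
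\end{generalproblem}

The expected answer is modelled on the standard description of normal subgroups~\cite{Vas,Abe}. For simply laced $\Phi$, a normal subgroup $H$ of $\Gamma$ lies in exactly one sandwich
$$\E(R,A)\leq H\leq\CC(A),\qquad A\trianglelefteq R,$$
between a relative elementary subgroup and a full congruence subgroup. An ideal of $C^*(\Gamma)$ should lie in a sandwich as well. Its lower bound should say that $\E(R,A)$ acts trivially, and its upper bound should come from representations induced from congruence subgroups. For $\Gamma=\SL_3(\ZZ)$ and $A=0$, this sandwich consists of all completions of the group algebra between the full and the reduced one.

The first results in this direction concerned the traces themselves. Bachir Bekka classified them for $\SL_n(\ZZ)$~\cite{Bek}. Jesse Peterson and Andreas Thom treated special linear groups over infinite fields and over certain localizations of rings of integers~\cite{PT}. Omer Lavi and Arie Levit treated $\E_n(R)$ for Noetherian $R$, when $n$ exceeds the stable rank~\cite{LL}. A classification of traces does not tell whether a given representation has one. That question was answered for lattices in simple Lie groups of higher rank by R\'emi Boutonnet and Cyril Houdayer~\cite{BH}. They showed that every unitary representation of such a lattice generates a $C^*$-algebra with a trace. They also showed that, for trivial centre, weakly mixing representations weakly contain the regular one, and uniformly recurrent subgroups are finite. This theory was extended to other arithmetic and $S$-arithmetic groups in~\cite{BBHP,BBH,BV}. For confined subgroups see also~\cite{HZ,BGL}.

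The proofs in~\cite{BH,BBHP,BBH,BV} use the boundary of an ambient group in which $\Gamma$ is a lattice. No such group is available for $\SL_n(\ZZ[x])$ or $\SL_n(\mathbb F_p[x,y])$. As far as we know, the existence of traces has not been established for these groups.

Here we solve the problem for all simply laced root systems. The sandwich is obtained for all Noetherian rings, and the traces for all commutative rings. There are no assumptions on the characteristic or on the stable rank.

We take the plan of the proof from the study of overgroups by Roman Lubkov and Ilia Nekrasov~\cite{LN}, which continues the work of Zenon Borevich and Nikolai Vavilov~\cite{BorV}. One attaches a level to the object, computes it by commutators that isolate a single root element, and reduces modulo the level by the standard commutator formula. In our setting, the role of the overgroup is played by the support of a positive definite function. An argument of Bekka~\cite{Bek} shows that this support is closed under suitable commutators with any subgroup that fixes the function. We prove that commutators with the maximal unipotent subgroup alone suffice to isolate a root element. That subgroup is amenable, so invariance under it can be obtained by averaging. A Noetherian induction then supplies a function from which the calculation can start.

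We do not treat multiply laced root systems. For arithmetic groups, the papers quoted above also find a trace in every invariant compact convex set of positive definite functions, and we do not claim this stronger property.

Section~\ref{sec:main} states the results, and Section~\ref{sec:not} fixes the notation and lists the facts that we quote. The proofs occupy Section~\ref{sec:proofs}. In~\S\ref{sub:sl3} we show the method on $\SL_3(\ZZ)$. The commutator calculations are made in~\S\ref{sub:tech}--\S\ref{sub:extr}, the level is treated in~\S\ref{sub:red}--\S\ref{sub:level}, and~\S\ref{sub:dom} deals with integral domains.

\section{Main results}\label{sec:main}

From now on $\Phi$ is one of $A_l$ $(l\geq2)$, $D_l$ $(l\geq4)$, $E_6$, $E_7$, $E_8$. The group scheme $G$ is a Chevalley--Demazure scheme of type $\Phi$, or $\GL_{l+1}$ if $\Phi=A_l$, and $\Gad$ is the adjoint scheme. We put $E=\E(\Phi,R)$ and fix a group $\Gamma$ with $E\leq\Gamma\leq G(R)$.

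For an ideal $A$ of $R$, let $\E(R,A)$ be the normal closure in $E$ of the root elements $x_\alpha(\xi)$, $\xi\in A$. Let $\CC(A)$ be the kernel of $\Gamma\to\Gad(R/A)$. If $R$ is Noetherian, there is a largest ideal $A^*\supseteq A$ such that $A^*/A$ is finite; ideals of this kind also govern the traces in~\cite{LL}.

Let $\pi$ be a unitary representation of $\Gamma$ on a nonzero Hilbert space, and let $C^*_\pi(\Gamma)$ be the $C^*$-algebra it generates. The \textit{level} of $\pi$ is the ideal
$$A=\{\xi\in R\mid\pi(x_\alpha(\xi))=1\},$$
which does not depend on the root $\alpha$. By a \textit{state of} $\pi$ we mean a state of $C^*_\pi(\Gamma)$, regarded as a positive definite function on $\Gamma$. A state $\varphi$ is \textit{standard for an ideal} $A$ if it is invariant under conjugation by $E$ and
$$\varphi=1\text{ on }\E(R,A),\qquad\varphi=0\text{ outside }\CC(A^*).$$

\begin{theorem}[Level computation]\label{thm:level}
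Let $R$ be Noetherian and let $\pi$ be a unitary representation of $\Gamma$ of level $A$. Then there exist ideals $A_1,\dots,A_k\supseteq A$, $k\geq1$, with
$$A_1^*\cap\dots\cap A_k^*=A^*,$$
and states $\varphi_1,\dots,\varphi_k$ of $\pi$ such that $\varphi_j$ is standard for $A_j$.
\end{theorem}

To read this as a sandwich, let $\mathcal I$ be the kernel of $\pi$ in $C^*(\Gamma)$. Let $\mathcal I(A)$ be the closed ideal generated by all $g-1$, $g\in\E(R,A)$, and let $\mathcal I(\varphi)$ be the kernel of the cyclic representation of $\varphi$. Then
$$\mathcal I(A)\subseteq\mathcal I\subseteq\mathcal I(\varphi_1)\cap\dots\cap\mathcal I(\varphi_k),$$
and the levels of both bounds lie between $A$ and $A^*$. Several states may be needed. An example is the sum of the regular representations of the two factors of $\SL_3(\ZZ\times\ZZ)$.

\begin{corollary}\label{cor:max}
Let $R$ be Noetherian and $\Gamma=E$. Every unitary representation of $\Gamma$ weakly contains a representation induced from a finite-dimensional representation of $\CC(A^*)/\E(R,A)$, for some ideal $A$. In particular, every maximal ideal of $C^*(\Gamma)$ is the kernel of such an induced representation.
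\end{corollary}

The next statement needs no finiteness assumption.

\begin{theorem}[Existence of traces]\label{thm:trace}
For every commutative ring $R$ and every unitary representation $\pi$ of $\Gamma$, the algebra $C^*_\pi(\Gamma)$ has a tracial state.
\end{theorem}

Recall that a subgroup is \textit{confined} if some finite subset of $\Gamma\setminus\{e\}$ meets all its conjugates.

\begin{theorem}[Integral domains]\label{thm:domain}
Let $R$ be an infinite integral domain and $G=\Gad$.
\begin{enumerate}
\item Every unitary representation of $\Gamma$ of level $0$, and hence every faithful one, weakly contains the regular representation.
\item Every confined subgroup of $\Gamma$ contains $\E(R,A)$ for some ideal $A\neq0$.
\item Every faithful minimal action of $\Gamma$ on a compact Hausdorff space is topologically free.
\end{enumerate}
\end{theorem}

\section{Principal notation}\label{sec:not}

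We write $[x,y]=xyx^{-1}y^{-1}$ and ${}^xy=xyx^{-1}$. The identity element is $e$.

Fix a set of positive roots and let $\theta$ be the highest root. The symbols $T$, $B$, $U$, $U^-$, $X_\alpha$ denote the split maximal torus, the Borel subgroup, the two maximal unipotent subgroups and the root subgroups. For a simple root $\beta$, the parabolic subgroup generated by $B$ and $X_{-\beta}$ is $P_\beta$. For an ideal $\fc$, the group $U(\fc)$ consists of the products of elements $x_\alpha(\xi)$ with $\alpha>0$ and $\xi\in\fc$. The group $\Gad$ acts faithfully on its Lie algebra, whose root vectors are denoted by $e_\alpha$.

For $\alpha\neq-\beta$, the commutator $[x_\alpha(\xi),x_\beta(\zeta)]$ equals $x_{\alpha+\beta}(\pm\xi\zeta)$ if $\alpha+\beta$ is a root, and equals $e$ otherwise. Every root is a sum of two roots, and any two root subgroups are conjugate in $E$, with the parameter preserved up to sign. It follows that the level $A$ of $\pi$ is indeed an ideal independent of $\alpha$, and that $\pi$ is trivial on $\E(R,A)$.

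The states of $\pi$ form a convex set, compact in the topology of pointwise convergence on $\Gamma$. The group $\Gamma$ acts on it by conjugation, and the word \textit{invariant} always refers to this action. The cyclic representation of a state of $\pi$ is weakly contained in $\pi$. A state of a representation weakly contained in $\pi$ is a state of $\pi$. If $|\varphi(h)|=1$, then $\varphi(gh)=\varphi(g)\varphi(h)$ for all $g$.

We quote the following facts.
\begin{enumerate}
\item[(F1)] The groups $\E(R,A)$, including $E$, are normal in $G(R)$, and $[\CC(A),E]\leq\E(R,A)$. This is the \textit{standard commutator formula}~\cite{Tad,Vas}; for $\GL_n$ see~\cite{Sus,BorV}.
\item[(F2)] If $R$ is a finitely generated ring, then $G(R)/E$ is nilpotent-by-abelian~\cite{Bak,HV}.
\item[(F3)] An amenable group acting by affine homeomorphisms on a nonempty compact convex set has a fixed point.
\item[(F4)] A group is not a union of finitely many cosets of subgroups of infinite index~\cite{Neu}.
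\end{enumerate}

\section{Proofs \& Computations}\label{sec:proofs}

We begin with $\SL_3(\ZZ)$. The result for this group is known~\cite{BH}, but our proof of it is short and shows the two steps of the general argument.

\subsection{The group $\SL_3(\ZZ)$}\label{sub:sl3}

The following lemma is a form of Bekka's argument~\cite{Bek}. It holds in any group.

\begin{lemma}\label{lem:bessel}
Let $N\trianglelefteq\Gamma$, let $W\leq\Gamma$, and let $\varphi$ be a $W$-invariant positive definite function with $\varphi(e)=1$. Suppose that $\varphi(g)\neq0$ and that the subgroup $W_0=\{w\in W\mid[g^{-1},w]\in N\}$ has infinite index in $W$. Then $\varphi([g^{-1},w])\neq0$ for some $w\in W\setminus W_0$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the cyclic representation of $\varphi$, with cyclic vector $v$. Choose $w_1,w_2,\ldots\in W$ in distinct left cosets of $W_0$ and put $v_i=\sigma({}^{w_i}g)v$. By invariance,
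$$\langle v_i,v\rangle=\varphi(g),\qquad\langle v_i,v_j\rangle=\varphi\bigl([g^{-1},w_j^{-1}w_i]\bigr).$$
If the conclusion failed, the vectors $v_i$ would be orthonormal, and Bessel's inequality would give $\varphi(g)=0$.
\end{proof}

Let $\pi$ be a faithful unitary representation of $\SL_3(\ZZ)$, and write $t_{ij}(\xi)$ for elementary transvections.

\textit{First step.} For every $m$, the spectrum of $\pi(t_{23}(1))$ contains a number $\lambda$ with $\lambda^{m!}\neq1$. By (F3), some state $\varphi$ with $\varphi(t_{23}(1))=\lambda$ is invariant under $t_{21}(\ZZ)$. Conjugation by $t_{21}(1)$ takes $t_{13}(k)$ to $t_{13}(k)t_{23}(k)$. Hence $\varphi(t_{13}(k))=0$ for $0<|k|\leq m$. By compactness and (F3), there is a $U(\ZZ)$-invariant state $\varphi$ which vanishes at $t_{13}(k)$ for all $k\neq0$.

\textit{Second step.} Suppose that $\varphi(g)\neq0$ and $g\neq e$. Let $P$ be the stabilizer of the line spanned by the first basis vector $v_1$, and let $V=t_{12}(\ZZ)t_{13}(\ZZ)$. We apply Lemma~\ref{lem:bessel} with $N=\{e\}$ up to three times.
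\begin{itemize}
\item If $g\notin P$, take for $W$ the stabilizer of $gv_1$ in $V$. It is infinite, and none of its nontrivial elements commutes with $g$. The commutator lies in $P$.
\item If $g\in P\setminus V$, take $W=V$. The commutator lies in $V$.
\item If $g\in V\setminus t_{13}(\ZZ)$, take $W=t_{23}(\ZZ)$. The commutator lies in $t_{13}(\ZZ)$.
\end{itemize}
We arrive at $\varphi(t_{13}(k))\neq0$ with $k\neq0$, a contradiction. So $\varphi$ is the indicator function $\delta_e$, and $\pi$ weakly contains the regular representation.

\subsection{Elementary calculations technique}\label{sub:tech}

In this subsection we work in $\Gad$. Call a ring \textit{admissible} if it is either an infinite domain or a Noetherian ring without nonzero finite ideals. In the second case $S/\fp$ is infinite for every associated prime $\fp$ of the ring $S$, because $S/\fp$ is isomorphic to an ideal. So an admissible ring has three properties. Its nilradical is nilpotent. Its zero divisors form a finite union of prime ideals of infinite index. Its minimal primes are finite in number and have infinite index.

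\begin{lemma}\label{lem:index}
Let $S$ be admissible, $g\in\Gad(S)$ and $ge_\gamma\neq e_\gamma$. Then the centralizer of $g$ in $X_\gamma(S)$ has infinite index.
\end{lemma}

\begin{proof}
Suppose that $g$ commutes with $x_\gamma(r)$ for all $r$ in a subgroup $L\leq S$ of finite index. The entries of the matrix ${}^gx_\gamma(t)-x_\gamma(t)$ are polynomials in $t$ which vanish on $L$. By (F4), the group $L$ contains arbitrarily many elements whose pairwise differences are not zero divisors. The Vandermonde determinant shows that these polynomials are zero. Thus $g$ commutes with $x_\gamma(t)$ over $S[t]$. Reducing modulo $t^2$, we get $ge_\gamma=e_\gamma$.
\end{proof}

\begin{lemma}\label{lem:centre}
Let $S$ be any ring. If $g\in U(S)T(S)U^-(S)$ fixes $e_\gamma$ for all $\gamma>0$, then $g\in X_\theta(S)$.
\end{lemma}

\begin{proof}
Write $g=utu^-$ with $u^-=\prod_{\delta>0}x_{-\delta}(c_\delta)$. Suppose that $u^-\neq e$, and take $\delta$ of least height with $c_\delta\neq0$. The component of weight zero in $u^-e_\delta$ is $c_\delta[e_{-\delta},e_\delta]$. It is nonzero, since some root takes the value $1$ on the coroot of $\delta$. But $u^-e_\delta=(ut)^{-1}e_\delta$ is a combination of positive root vectors. Hence $u^-=e$.

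For simple $\gamma$, the coefficient of $e_\gamma$ in $ute_\gamma$ is $\gamma(t)$. Hence $t=e$. Finally, let $u=\prod_{\delta>0}x_\delta(d_\delta)\notin X_\theta(S)$, and take $\delta$ of least height with $d_\delta\neq0$. Then $\delta\neq\theta$, so $\gamma+\delta$ is a root for some simple $\gamma$. The coefficient of $e_{\gamma+\delta}$ in $ue_\gamma$ is $\pm d_\delta\neq0$, a contradiction.
\end{proof}

The next lemma replaces the first two cases in~\S\ref{sub:sl3}. It uses the Bruhat decomposition in the way that is usual in the study of normal subgroups.

\begin{lemma}\label{lem:descent}
Let $D$ be an infinite domain with fraction field $K$, let $\fc\neq0$ be an ideal of $D$, and let $g\in\Gad(K)\setminus U(K)$. There is an infinite subgroup $W\leq U(\fc)$, in which $g$ has finite centralizer, with the following property.
\begin{enumerate}
\item If $g\in P_\beta(K)$ for some simple $\beta$, then $[g^{-1},w]\in U(K)$ for all $w\in W$.
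\item Otherwise there is a simple $\beta$ such that $[g^{-1},w]\in P_\beta(K)$ for all $w\in W$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The unipotent radical $V$ of $P_\beta$ is generated by the $X_\gamma$ with $\gamma>0$, $\gamma\neq\beta$. We claim that $g$ moves $e_\gamma$ for one of these $\gamma$. Suppose it does not. Write $g=lv$ with $v\in V(K)$ and $l$ in the standard Levi subgroup; then $l\neq e$. Grade the Lie algebra of $V$ by the sum of the coefficients at the simple roots other than $\beta$. The element $l$ preserves the grading, and $v$ acts trivially on the associated graded space. So $l$ also fixes all these $e_\gamma$.

Let $\beta'$ be a simple root adjacent to $\beta$. The elements of the Levi subgroup outside $T(K)X_\beta(K)$ move the line $Ke_{\beta+\beta'}$, so $l=tx_\beta(a)$. Since $l$ fixes $e_{\beta'}$, we have $a=0$. Now $\beta+\beta'$ and all simple roots other than $\beta$ are trivial on $t$. Hence $l=e$, and the claim follows.

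Take $W=x_\gamma(\fc)$, where $ge_\gamma\neq e_\gamma$. The equation ${}^gx_\gamma(r)=x_\gamma(r)$ is a nontrivial polynomial condition on $r\in K$, so it has finitely many solutions. All the commutators lie in $V(K)$.

(2) Write $g=unb$, where $u\in U(K)$, $b\in B(K)$, and $n$ represents an element $\omega\neq1$ of the Weyl group. Choose a simple root $\beta$ with $\alpha=-\omega\beta>0$ and put
$$W=U(\fc)\cap{}^uX_\alpha(K).$$
The coordinates of ${}^ux_\alpha(\xi)$ in $U$ are polynomials in $\xi$ without constant term. They lie in $\fc$ for all $\xi$ in some nonzero ideal of $D$, so $W$ is infinite. Moreover, $g^{-1}Wg\leq b^{-1}X_{-\beta}(K)b$. The latter group lies in $P_\beta(K)$ and meets $B(K)$ trivially. Hence the commutators lie in $P_\beta(K)$, and no nontrivial element of $W$ commutes with $g$.
\end{proof}

\subsection{Extraction of a root element}\label{sub:extr}

We can now carry out the second step of~\S\ref{sub:sl3} over any admissible ring.

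\begin{proposition}\label{prop:extr}
Let $I\subseteq J$ be ideals of $R$ such that $S=R/I$ is admissible, and put $N=\CC(I)$. Let $\varphi$ be a $U(R)$-invariant positive definite function on $\Gamma$ with $\varphi(e)=1$. If $\varphi$ vanishes on $Nx_\theta(\xi)$ for all $\xi\in J\setminus I$, then $\varphi$ vanishes on $\CC(J)\setminus N$.
\end{proposition}

\begin{proof}
Let $\Sigma\subseteq\Gad(S)\setminus\{e\}$ be the image of the set of all $g\in\CC(J)\setminus N$ with $\varphi(g)\neq0$. We must show that $\Sigma$ is empty. By hypothesis, it does not meet $X_\theta(S)$. The group $\CC(J)$ is normal, and $U(R)$ maps onto $U(S)$. So Lemma~\ref{lem:bessel} gives the following rule.
\begin{itemize}
\item[$(*)$] If $g\in\Sigma$ and the centralizer of $g$ has infinite index in a subgroup $W\leq U(S)$, then $[g^{-1},w]\in\Sigma$ for some $w\in W$.
\end{itemize}
Let $\fn$ be the nilradical of $S$, and let $M\leq\Gad(S)$ be the preimage of $U(S/\fn)$.

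\textit{The set $\Sigma$ does not meet $M$.} Order a basis of the Lie algebra by height. The matrices which are strictly triangular modulo $\fn$ form a nilpotent ring, so the group $M$ is nilpotent. Suppose that $\Sigma$ meets $M$. Choose $g\in\Sigma$ in the last term of the lower central series of $M$ that meets $\Sigma$. For $\gamma>0$, no commutator $[g^{-1},x_\gamma(r)]$ belongs to $\Sigma$. By $(*)$ and Lemma~\ref{lem:index}, the element $g$ fixes all $e_\gamma$ with $\gamma>0$. The big cell $UTU^-$ is an open subscheme and $\fn$ is nilpotent, so $M\subseteq U(S)T(S)U^-(S)$. Lemma~\ref{lem:centre} now gives $g\in X_\theta(S)$, a contradiction.

\textit{The set $\Sigma$ is empty.} Let $g\in\Sigma$. Since $g\notin M$, there is a minimal prime $\fp$ such that the image $\hat g$ of $g$ in $\Gad(K)$ is not in $U(K)$. Here $K$ is the fraction field of the infinite domain $D=S/\fp$. Let $\fc$ be the intersection of the other minimal primes, or $S$ if there are none. Its image in $D$ is a nonzero ideal.

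Apply Lemma~\ref{lem:descent} to $\hat g$ and this ideal, and let $W$ be the preimage in $U(\fc)$ of the resulting subgroup. The centralizer of $g$ has infinite index in $W$. So $(*)$ gives an element $g'=[g^{-1},w]\in\Sigma$. It is trivial modulo every minimal prime other than $\fp$, and it is not in $M$. Hence its image $\hat g'$ in $\Gad(K)$ is not in $U(K)$.

In case (1) of Lemma~\ref{lem:descent} this is already a contradiction. In case (2) we have $\hat g'\in P_\beta(K)\setminus U(K)$. Repeating the argument with $g'$ and the same $\fp$ puts us in case (1).
\end{proof}

\subsection{Level reduction}\label{sub:red}

In this subsection $R$ is Noetherian and $\pi$ has level $A$. We put
$$N=\CC(A^*),\qquad\fa=\{r\in R\mid rA^*\subseteq A\}.$$
The ring $R/A^*$ is admissible. The ring $R/\fa$ acts faithfully on the finite group $A^*/A$, so it is finite. Since $\fa$ is finitely generated, $R/\fa^2$ is finite too.

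\begin{lemma}\label{lem:reduction}
We have $[N,\E(R,\fa^2)]\leq\E(R,A)$.
\end{lemma}

\begin{proof}
Let $z\in N$ and $r\in\fa$. In the adjoint representation, $z\equiv e$ modulo $A^*$ and $x_\delta(r)\equiv e$ modulo $\fa$. So these matrices commute modulo $A$. By (F1), the commutator $[z,x_\delta(r)]$ lies in $E\cap\CC(A)$, and is therefore central in $E/\E(R,A)$. Consequently, modulo $\E(R,A)$, the element $z$ centralizes
$$[x_\delta(r),x_\varepsilon(r')]=x_{\delta+\varepsilon}(\pm rr'),\qquad r,r'\in\fa,$$
whenever $\delta+\varepsilon$ is a root. These elements normally generate $\E(R,\fa^2)$ in $E$, and $N$ is normal.
\end{proof}

Let $Y$ be the spectrum of the commutative $C^*$-algebra generated by $\pi(X_\theta(R))$. We regard its points as characters of the additive group of $R$; all of them are trivial on $A$. We say that a finite family of ideals \textit{covers} $Y$ if every $\psi\in Y$ is trivial on at least one of them. An ideal $J\supseteq A$ is \textit{large} if $J/A$ is infinite. For $\xi\notin A^*$ the ideal $\fa^2\xi+A$ is large, because it has finite index in $R\xi+A$.

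The next lemma is the general form of the first step of~\S\ref{sub:sl3}.

\begin{lemma}\label{lem:start}
Let $\Xi\subseteq R\setminus A^*$. Suppose that no finite family of the ideals $\fa^2\xi+A$, $\xi\in\Xi$, covers $Y$. Then $\pi$ has a $U(R)$-invariant state which vanishes on $Nx_\theta(\xi)$ for all $\xi\in\Xi$.
\end{lemma}

\begin{proof}
For each $\xi$, the coset $Nx_\theta(\xi)$ is stable under conjugation by $U(R)$. So the states vanishing on it form a compact convex $U(R)$-invariant set. By compactness and (F3), it suffices to find a state vanishing on finitely many cosets $Nx_\theta(\xi_1),\dots,Nx_\theta(\xi_m)$.

Choose a root $\beta$ such that $\gamma=\beta-\theta$ is a root. Then $X_\beta$ commutes with $X_\gamma$ and with $X_\theta$, and
\begin{equation}\label{eq:shift}
{}^{x_\gamma(r)}x_\theta(\xi)=x_\theta(\xi)\,x_\beta(\pm r\xi).
\end{equation}
The groups $X_\beta(R)$ and $X_\theta(R)$ are conjugate. By hypothesis, the algebra generated by $\pi(X_\beta(R))$ therefore has a character $\psi$ which is nontrivial on each $x_\beta(\fa^2\xi_i)$. The states of $\pi$ extending $\psi$ form a nonempty compact convex set, stable under $X_\gamma(R)$. Let $\varphi$ be a fixed point in it.

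Let $g=zx_\theta(\xi_i)$ with $z\in N$, and let $r\in\fa^2$. By Lemma~\ref{lem:reduction} and~\eqref{eq:shift},
$$\varphi(g)=\varphi\bigl({}^{x_\gamma(r)}g\bigr)=\varphi\bigl(g\,x_\beta(\pm r\xi_i)\bigr)=\varphi(g)\,\psi\bigl(x_\beta(\pm r\xi_i)\bigr).$$
For a suitable $r$ the last factor is not $1$. Hence $\varphi(g)=0$.
\end{proof}

\begin{proposition}\label{prop:standard}
If no finite family of large ideals covers $Y$, then $\pi$ has a state which is standard for $A$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:start} with $\Xi=R\setminus A^*$, and then Proposition~\ref{prop:extr} with $I=A^*$ and $J=R$. We obtain a state which vanishes outside $N$. All such states form a compact convex $E$-invariant set. By Lemma~\ref{lem:reduction}, the group $\E(R,\fa^2)$ acts on this set trivially. By (F1), the centre of $E/\E(R,\fa^2)$ has finite index, so this quotient is amenable. Any fixed point is standard for $A$.
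\end{proof}

\subsection{Level computation}\label{sub:level}

We keep the notation of~\S\ref{sub:red}. It remains to remove the hypothesis of Proposition~\ref{prop:standard}, which we do by passing to a representation of higher level.

Call a large ideal $J$ \textit{basic} if $J/A$ is isomorphic to $R/\fp$ for a prime ideal $\fp$. Every large ideal contains a basic one. Indeed, a finitely generated module is finite if all its associated primes have finite index. If $J$ is basic, then every nonzero submodule of $J/A$ is infinite, and any finitely many of them have nonzero intersection. In particular, $J\cap A^*=A$.

\begin{proposition}\label{prop:main}
Let $J$ be a basic ideal. Then there is an ideal $A'$ with $A'\cap J=A$ such that $\pi$ has a state which is standard for $A'$.
\end{proposition}

\begin{proof}
Consider the representations weakly contained in $\pi$ whose level meets $J$ exactly in $A$. Choose one of them, $\pi'$, with maximal level $A'$. Then $(J+A')/A'\cong J/A$. Replacing $\pi$, $A$, $J$ by $\pi'$, $A'$, $J+A'$, we may assume the following.
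\begin{itemize}
\item[$(**)$] If a representation is weakly contained in $\pi$ and its level meets $J$ exactly in $A$, then its level is $A$.
\end{itemize}
By Proposition~\ref{prop:standard}, it suffices to show that no finite family of large ideals covers $Y$.

Suppose that some such family does. A family still covers $Y$ if we add members to it or shrink its members. So $Y$ is covered by basic ideals $J_0,J_1,\dots,J_k$ with $J_0\subseteq J$. Choose such a family with $k$ as small as possible. We have $k\geq1$, because $\pi$ is not trivial on $x_\theta(J_0)$.

Put $\Xi=\bigcup_{i<k}(J_i\setminus A)$; this set is disjoint from $A^*$. Suppose that finitely many ideals $\fa^2\xi+A$, $\xi\in\Xi$, cover $Y$. For each $i<k$, those of them with $\xi\in J_i$ contain a common basic ideal $J_i'\subseteq J_i$. Then $J_0',\dots,J_{k-1}'$ cover $Y$, contrary to the choice of $k$. So Lemma~\ref{lem:start} applies to $\Xi$ and gives a $U(R)$-invariant state $\varphi$. Apply Proposition~\ref{prop:extr} to the ideals $A^*\subseteq J_i+A^*$. It shows that $\varphi$ vanishes on $\CC(J_i+A^*)\setminus N$ for each $i<k$. In particular,
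\begin{equation}\label{eq:vanish}
\varphi\bigl({}^gx_\theta(\xi)\bigr)=0\qquad\text{for }g\in E,\ \xi\in J_i\setminus A,\ i<k.
\end{equation}

Let $\sigma$ be the cyclic representation of $\varphi$, with cyclic vector $v$, and fix $g\in E$. Since $J_0,\dots,J_k$ cover $Y$, we have $\prod_{i=0}^k\bigl(1-\pi(x_\theta(\xi_i))\bigr)=0$ for all $\xi_i\in J_i$. This identity passes to $\sigma$, and conjugating it gives
$$\prod_{i=0}^k\Bigl(1-\sigma\bigl({}^gx_\theta(\xi_i)\bigr)\Bigr)=0\qquad\text{for all }\xi_i\in J_i.$$
Let $Q_i$ be the projection onto the vectors fixed by $\sigma({}^gx_\theta(J_i))$. It is a strong limit of convex combinations of these unitaries. Hence the $Q_i$ commute and $\prod_{i=0}^k(1-Q_i)=0$.

For $i<k$, the vectors $\sigma({}^gx_\theta(\xi))v$, $\xi\in J_i/A$, form an infinite orthonormal family by~\eqref{eq:vanish}. They all have the same image under $Q_i$, so $Q_iv=0$. It follows that $(1-Q_k)v=0$.

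Thus $v$ is fixed by ${}^gx_\theta(J_k)$ for every $g\in E$, and hence by $\E(R,J_k)$. This subgroup is normal in $\Gamma$ and $v$ is cyclic. So the level $A''$ of $\sigma$ contains $J_k$, and $A''\neq A$. On the other hand, \eqref{eq:vanish} gives $A''\cap J_0=A$. Since $J$ is basic, this implies $A''\cap J=A$, contrary to $(**)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
If $R/A$ is finite, there are no large ideals, and Proposition~\ref{prop:standard} applies. Otherwise put $D_0=R$ and proceed by induction. As long as $D_{j-1}$ is large, choose a basic ideal $J_j\subseteq D_{j-1}$. Proposition~\ref{prop:main} gives an ideal $A_j$ with $A_j\cap J_j=A$ and a state $\varphi_j$ standard for $A_j$. Put $D_j=D_{j-1}\cap A_j^*$.

The module $(A_j^*\cap J_j)/A$ embeds in $A_j^*/A_j$, so it is finite, and therefore zero. Also $J_i\subseteq A_j^*$ for $i>j$. Hence the sum of the nonzero modules $J_j/A$ is direct. Since $R$ is Noetherian, the process stops at some $D_k\subseteq A^*$. Conversely, $(A^*+A_j)/A_j$ is finite, so $A^*\subseteq A_j^*$ for all $j$. Thus $D_k=A^*$.
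\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
By Theorem~\ref{thm:level}, a given representation has a state which is standard for some ideal $A$. This state vanishes outside $N=\CC(A^*)$. So its cyclic representation is induced from a representation of $N/\E(R,A)$.

The group $N/\CC(A)$ is finite, since it consists of matrices over $R/A$ congruent to $e$ modulo $A^*/A$. The group $\CC(A)/\E(R,A)$ is central by (F1). Hence the irreducible unitary representations of $N/\E(R,A)$ are finite-dimensional. Every representation weakly contains an irreducible one, and induction preserves weak containment. This proves the first assertion, and the second is a special case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
Let $R_0\subseteq R$ be a finitely generated subring, and put $\Gamma_0=\Gamma\cap G(R_0)$. By Theorem~\ref{thm:level}, the $\E(\Phi,R_0)$-invariant states of $\pi|_{\Gamma_0}$ form a nonempty compact convex set. The group $\Gamma_0/\E(\Phi,R_0)$ acts on it and is amenable by (F2). A fixed point is a tracial state of $C^*_\pi(\Gamma_0)$. Extend it to a state $\varphi_{R_0}$ of $C^*_\pi(\Gamma)$.

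The group $\Gamma$ is the directed union of the groups $\Gamma_0$. So any cluster point $\tau$ of the net $(\varphi_{R_0})$ satisfies $\tau(gh)=\tau(hg)$ for all $g,h\in\Gamma$.
\end{proof}

\subsection{Groups over integral domains}\label{sub:dom}

Now $R$ is an infinite domain and $G=\Gad$, so that $\CC(0)=\{e\}$.

\begin{proof}[Proof of Theorem~\ref{thm:domain}]
(1) First let $R$ be Noetherian. Then $A=A^*=0$. In a domain, a finite intersection of nonzero ideals is nonzero. So one of the ideals $A_j^*$ in Theorem~\ref{thm:level} is zero, and $\varphi_j=\delta_e$. The cyclic representation of $\delta_e$ is the regular one.

If $R$ is not Noetherian, it is not a union of finite fields. Hence it is a directed union of infinite finitely generated subrings. Apply the Noetherian case to each of them, extend the states, and take a cluster point as in the preceding proof.

(2) Suppose that a finite set $F\subseteq\Gamma\setminus\{e\}$ meets all conjugates of $H$. Let $\mathcal C$ be the closed convex hull of the indicator functions of these conjugates. It consists of positive definite functions with $\sum_{f\in F}\varphi(f)\geq1$, so $\delta_e\notin\mathcal C$. For a conjugate $H'$ of $H$, put $L_\alpha=\{\xi\in R\mid x_\alpha(\xi)\in H'\}$.

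We claim that there are an ideal $J\neq0$ and a number $m$ such that
\begin{equation}\label{eq:bounded}
[J:J\cap L_\alpha]\leq m\qquad\text{for all }H'\text{ and all }\alpha\in\Phi.
\end{equation}
Suppose not, and let $\beta,\gamma$ be as in~\eqref{eq:shift}. Given nonzero $\xi_1,\dots,\xi_s\in R$ and a number $m$, put $J=\xi_1\cdots\xi_sR$. Since root subgroups are conjugate, we can choose $H'$ with $[J:J\cap L_\beta]>m$. By~\eqref{eq:shift}, the set of all $r$ with ${}^{x_\gamma(r)}x_\theta(\xi_i)\in H'$ is either empty or a coset of $\{r\mid r\xi_i\in L_\beta\}$. This subgroup has index greater than $m$ in $R$.

Average the indicator function of $H'$ over conjugation by $X_\gamma(R)$, using an invariant mean. The result $\varphi\in\mathcal C$ satisfies $0\leq\varphi(x_\theta(\xi_i))\leq1/m$ for all $i$. By compactness and (F3), some $U(R)$-invariant function in $\mathcal C$ vanishes at $x_\theta(\xi)$ for all $\xi\neq0$. By Proposition~\ref{prop:extr} it equals $\delta_e$. This contradiction proves~\eqref{eq:bounded}.

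Write $\theta=\delta+\varepsilon$ as a sum of two roots. The commutator formula gives $L_\delta L_\varepsilon\subseteq L_\theta$. So multiplication by $b\in J\cap L_\delta$ induces a map $J/(J\cap L_\varepsilon)\to J/(J\cap L_\theta)$, and there are at most $m^m$ such maps. Therefore the ideal
$$J'=\{b\in J\mid bJ\subseteq L_\theta\}$$
has index at most $m^{m+1}$ in $J$. Fix $m^{m+1}+1$ distinct elements $b_i$ of the infinite ideal $J$, and put $c=\prod_{i<j}(b_i-b_j)\neq0$. Whatever $H'$ is, one factor of $c$ lies in $J'$, so $c\in J'$. Thus $x_\theta(cJ)$ lies in every conjugate of $H$, and $\E(R,cJ)\leq H$.

(3) Suppose that $g\neq e$ fixes a nonempty open set pointwise. By minimality and compactness, finitely many translates of this set cover the space. So every point is fixed by one of finitely many conjugates of $g$, and the point stabilizers are confined. By (2), a point stabilizer contains a nontrivial normal subgroup of $\Gamma$. This subgroup fixes a dense orbit pointwise, so the action is not faithful.
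\end{proof}

\begin{remark}
The rank assumption cannot be dropped. The group $\mathrm{PSL}_2(\ZZ)$ is virtually free, and it has many faithful minimal actions and unitary representations of a nonstandard kind. In our argument, rank at least $2$ is used in~\eqref{eq:shift} and in the fact that the parabolic subgroups $P_\beta$ are proper.
\end{remark}

\end{document}
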